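\documentclass[reqno,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}

\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[subsubsection]{Remark}
\newtheorem{example}[subsubsection]{Example}
\numberwithin{equation}{section}
\newcommand{\A}{\mathbb A}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fL}{\mathfrak L}
\newcommand{\fX}{\mathfrak X}
\newcommand{\cS}{\mathcal S}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
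\newcommand{\GL}{\operatorname{GL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Pl}{\operatorname{Pl}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\temp}{{\mathrm{temp}}}
\newcommand{\ip}[1]{\langle #1\rangle}

\title{The Plancherel formula for asymptotically finite functions in arbitrary rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A Plancherel formula is proven for the regularized inner product of two asymptotically finite functions on the automorphic quotient of any connected reductive group over a number field. The exponents are arbitrary; when they are critical, the formula decomposes every coefficient of the Laurent expansion that replaces the inner product. This extends results of Sakellaridis for $\PGL_2$ and $\PGL_2\times\PGL_2$, and applies to all products of automorphic forms. The terms are residues of the integrand in Langlands' $L^2$-formula. They converge as distributions in general, and absolutely, up to principal values, for general linear groups.
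\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{The Plancherel formula}

Let $G$ be a connected reductive group over a number field $k$ with ring of adeles $\A$, and let $[G]=G(k)\backslash G(\A)$. We write $\fa$ for the real span of the cocharacters of a maximal split torus, $\fa^+$ for the closed dominant chamber, and $W$ for the Weyl group. We fix a $W$-invariant inner product on $\fa$.

Kernels of convolution operators and products of Eisenstein series usually fail to be square integrable, but they fail in a controlled way. Along finitely many rays $v\in\fa^+$ they are asymptotic to generalized eigenfunctions, with exponents in finite multisets $E(v)\subset\CC$. Such functions are called \emph{asymptotically finite} \cite{Sa16}, and form a space $\cS_E^+([G])$; see Definition \ref{def-af}. A pair $(E_1,E_2)$ is \emph{critical} if $s_1+s_2=0$ for some $v$ and some $s_i\in E_i(v)$. For any other pair there is a regularized, invariant ``inner product''
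$$\ip{\varphi_1,\varphi_2}^*=\int_{[G]}^*\varphi_1\varphi_2,\qquad \varphi_i\in\cS^+_{E_i}([G]).$$
Our goal is its spectral decomposition.

Consider affine subspaces $L\subset\fa_\CC^*$ whose direction is defined over $\RR$. Let $c_L$ be the point of $\Re L$ nearest to the origin, and put $L^\temp=\{\lambda\in L:\Re\lambda=c_L\}$. For Schwartz functions, Langlands' theorem has the form
\begin{equation}\label{Langlands}
\ip{\varphi_1,\varphi_2}=\sum_\pi\int_{L_\pi^\temp}A_\pi(\lambda)\,d\lambda.
\end{equation}
Here $\pi$ runs over the discrete spectra of Levi subgroups, $A_\pi$ is built from pairings of the $\varphi_i$ with Eisenstein series, and $\lambda$ is the exponent of the cuspidal support. We symmetrize the sum under $W$.

By a \emph{spectral distribution} we mean a finite sum of rapidly decreasing distributions (\S\ref{sspackets}) on spaces $c+i\fa^*$, each supported on some $L^\temp$ with $c_L=c$. It can be evaluated on the algebra $\cM$ of $W$-invariant entire functions on $\fa_\CC^*$ of polynomial growth in vertical strips. This algebra acts on $\cS_E^+([G])$, and so do the projections $\varphi\mapsto\varphi_\chi$ onto cuspidal data (\S\ref{ssmult}). A level is fixed throughout.

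\begin{theorem}\label{main}
Let $(E_1,E_2)$ be non-critical. For every cuspidal datum $\chi$ and all $\varphi_i\in\cS^+_{E_i}([G])$, there is a unique $W$-invariant spectral distribution $\cJ_\chi$ such that
$$\ip{m\varphi_{1,\chi},\varphi_2}^*=\cJ_\chi(m)\qquad\text{for all }m\in\cM.$$
It has the following properties.
\begin{enumerate}
\item We have $\ip{\varphi_1,\varphi_2}^*=\sum_\chi\cJ_\chi(1)$, and the sum converges absolutely.
\item The map $(\varphi_1,\varphi_2)\mapsto\cJ_\chi$ is bilinear, continuous and $G(\A)$-invariant. Replacing $\varphi_1$ by $m\varphi_1$ multiplies $\cJ_\chi$ by $m$.
\item The subspaces $L$ can be taken in a finite set independent of the $\varphi_i$. Each is the intersection of a subspace defined over $\RR$, from a finite list independent of the exponents, with the zero sets of some of the forms
\begin{equation}\label{charged}
\ip{w\lambda,v}-s_1,\qquad -\ip{w\lambda,v}-s_2\qquad(w\in W,\ s_i\in E_i(v)).
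\end{equation}
\item For $K$-finite $\varphi_i$ and test functions $\psi$,
$$\cJ_\chi(\psi)=\sum_{\pi}\ \sum_{L\subset L_\pi}\ \int_{L^\temp+0\varepsilon_L}\Res_L(\psi A_\pi)\,d\lambda,$$
where $\pi$ runs over the terms of \eqref{Langlands} belonging to $\chi$. The Jeffrey--Kirwan residue $\Res_L$ and the boundary value ``$+0\varepsilon_L$'' are defined in \S\ref{ssres}.
\end{enumerate}
\end{theorem}

For a critical pair, one deforms the exponents and obtains a Laurent series. Each of its coefficients has a decomposition of the same kind (Theorems \ref{variation} and \ref{explicit}). Thus no exponent is excluded.

\begin{theorem}\label{mainGL}
Let $G$ be a product of groups $\GL_n$ and $\PGL_n$. Then one finite set of subspaces $L$ serves for all $\chi$, and
$$\ip{m\varphi_1,\varphi_2}^*=\sum_\chi\sum_{L,\gamma}\int_{L^\temp}\partial^\gamma m(\lambda)\,\frac{g_{\chi,L,\gamma}(\lambda)}{p_L(\lambda+0\varepsilon_L)}\,d\lambda.$$
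Here $\partial^\gamma$ runs over finitely many derivatives normal to $L$, and $p_L$ is a product of affine forms independent of $\chi$ and the $\varphi_i$. The $g_{\chi,L,\gamma}$ are Schwartz functions on $L^\temp$, depending bilinearly, continuously and invariantly on $(\varphi_1,\varphi_2)$, and their sum over $\chi$ converges absolutely in the Schwartz space.
\end{theorem}

Regularized inner products in rank one go back to Zagier \cite{Za} and Casselman \cite{Ca}, and Michel and Venkatesh \cite[\S4.3]{MV} gave a Plancherel formula for $\PGL_2$ under restrictions on the exponents. The closest earlier work is that of Sakellaridis \cite{Sa17}. He treats $\PGL_2$ with any non-critical pair of exponents (\S3.7). He also treats $\PGL_2\times\PGL_2$ for the diagonal ray and trivial exponents, when one function is a kernel function (\S4.6), and he proposes the general case as a route to the relative trace formula.

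In higher rank, expansions are known for particular functions. These include kernel functions \cite{Ar82,FLM}, the theta series of the Galois symmetric space of $\GL_n$ \cite{La06,Ch} and of the Rankin--Selberg variety \cite{Bo}, and the square of a degenerate Eisenstein series on $\GL_n$ \cite{DJN}. The authors of the last paper note that no general regularized decomposition is available for $n>2$. Franke's work \cite{Fr} is an earlier use of $L^2$-theory for growing functions on an arbitrary group.

Two things are not done here. First, we do not identify the residues with periods or $L$-values, as several of these papers do in their cases. Second, for general $G$ we do not prove that the individual integrals in (4) converge absolutely at infinity, only that their sum is a rapidly decreasing distribution. The residues involve derivatives of Eisenstein series of arbitrary order on the unitary axis, and polynomial bounds for these are not known for all groups; cf.\ \cite{La13}.

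\subsection{Overview of the method}

In \cite{Sa17}, a contour is shifted through the positive chamber, where an estimate of Harish-Chandra controls the intertwining operators. In higher rank the contours have to leave that chamber, and they meet poles caused by zeros of $L$-functions. The cancellation of those poles is delicate even for $L^2$-functions \cite{DHO}. We prove parts (1)--(3) without shifting any contour of an Eisenstein series.

Every asymptotically finite function is a finite sum of integrals, over cones, of translated pseudo-Eisenstein series. This reduces the problem to one function $\cK(Z,t)$ on a vector space. The variable $Z$ is dual to $\lambda$, and $t$, with dual variable $\mu$, records the translations. We call a function \emph{tame at $d$} if it has a spectral expansion on finitely many affine subspaces, with contours through the points where $\frac12|\lambda|^2-\mu\cdot d$ is smallest.

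Langlands' theorem for $G$ shows that $\cK$ is tame at $0$. His theorem for Levi subgroups shows that it is tame far out on each positive coordinate axis. The main point is that \emph{the set of $d$ at which a function is tame is convex} (Proposition \ref{convex}), a refinement of the classical convexity of the domain of a Laplace transform. Hence $\cK$ is tame on a whole orthant, and this property survives integration in $t$ against growing exponentials.

Once the expansion is known to exist, we compute it near one point at a time, using a multiplier that removes all but finitely many polar hyperplanes.

The points $c_L$ come from Langlands \cite{Lan}, and our uniqueness statement is modeled on the residue calculus of Heckman and Opdam \cite[\S3]{HO}. The continuity of multipliers is proven by an argument with weighted $L^2$-spaces of the kind used in \cite[\S2.9]{BCZ}. Orienting the poles, and removing exponents by an invariant polynomial, are ideas from \cite{Sa17}.

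\subsection{Notational habits}

Parabolic subgroups $P=M_PN_P$ are standard, and $[G]_P=M_P(k)N_P(\A)\backslash G(\A)$. The symbols $\fa_P\subset\fa$, $\rho_P$ and $H_P:G(\A)\to\fa_P$ have their usual meaning, relative to a good maximal compact subgroup $K$. We drop the index for the minimal parabolic, and identify $\fa$ with $\fa^*$. For $X\in\fa$, the element $e^X$ of the connected real split torus satisfies $H(e^X)=X$. We fix a height $\|g\|$ on $G(\A)$, and let $\|g\|_P$ be its infimum over $M_P(k)N_P(\A)g$.

All functions are right invariant under a fixed compact open subgroup of the finite adeles, the level. Our constructions are compatible with shrinking it, which gives a meaning to $G(\A)$-invariance. Derivatives on $G(\A)$ are taken with respect to $U(\mathfrak g_\infty)$. All pairings are bilinear.

The Schwartz space $\cS([G]_P)$ consists of the functions whose derivatives are $O(\|g\|_P^{-N})$ for all $N$. For $P\subset Q$, summation over $P(k)\backslash Q(k)$ is a continuous map $\Psi_P^Q:\cS([G]_P)\to\cS([G]_Q)$, adjoint to the constant term $F\mapsto F_P$. We write $\Psi$ for $\Psi_P^G$. For $X\in\fa_P$, put
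$$\tau(X)f(g)=e^{\ip{\rho,X}}f(e^{-X}g),\qquad D_X=-\tfrac{d}{dr}\tau(rX)\big|_{r=0}.$$
The operator $\tau(X)$ preserves the pairing on $[G]_P$, and commutes with $\Psi_P^Q$ if $X\in\fa_Q$.

An \emph{affine form} is a non-zero affine function with real linear part and complex constant term. A \emph{flat} is a non-empty affine subspace cut out by affine forms. A \emph{strip} is a region defined by a bound on the real part. A \emph{Paley--Wiener function} is an entire function of rapid decay in every strip.

\section{Cusps, asymptotically finite functions, and regularized integrals}

\subsection{Fans and asymptotically finite functions}

Fix a simplicial fan $\Sigma$ with support $\fa^+$, and a generator $v$ of each of its rays. Every $Y\in\fa^+$ is uniquely a sum $\sum x_v(Y)v$ with $x_v(Y)\ge0$, in which the generators that occur span a cone of $\Sigma$. The functions $x_v$ are Lipschitz.

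For $X\in\fa^+$, let $P_X$ be the parabolic whose Levi subgroup is the centralizer of $e^X$. For a cone $C$, let $v_C$ be the sum of its generators, and put $P_C=P_{v_C}$ and $x_C=\min_{v\in C}x_v$.

For a function $\varphi$ on $G(\A)$, put $\tilde\varphi(Y,y)=e^{-\ip{\rho,Y}}\varphi(e^Yy)$. Given a function $b\ge0$ on $\fa^+$, we say that a function of $(Y,y)$ is $O(e^{-\infty b})$ if there is an $A$ such that each of its derivatives is $O(e^{A|Y|-Nb(Y)})$ on $\fa^+$, for every $N$, locally uniformly in $y$.

\begin{definition}\label{def-af}
Let $E$ assign a finite multiset $E(v)\subset\CC$ to each $v$, and put $p_v(x)=\prod_{s\in E(v)}(x-s)$. The space $\cS_E^+([G])$ consists of the smooth functions $\varphi$ of uniform moderate growth on $[G]$ such that
$$p_v(\partial_v)\tilde\varphi=O(e^{-\infty x_v})\qquad\text{for every }v.$$
\end{definition}

This is a formulation, suited to our purposes, of the notion introduced in \cite[\S5]{Sa16}.

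\begin{example}
If all $E(v)$ are empty, we get $\cS([G])$. The spaces $\cS^+_s$ of \cite{Sa17} correspond to a single exponent on the ray of $\PGL_2$, or on the diagonal ray of $\PGL_2\times\PGL_2$.

If $\varphi$ is an automorphic form, then $\tilde\varphi-\tilde\varphi_{P_v}=O(e^{-\infty x_v})$ by approximation by the constant term \cite[I.2.10]{MW}, and $\varphi_{P_v}$ is $D_v$-finite. Hence every finite product of automorphic forms belongs to some $\cS_E^+([G])$, for any fan.
\end{example}

\subsection{Pseudo-Eisenstein series}

On functions on $[G]_P$, for $v\in\fa_P$, consider the operators
$$I_{v,s}=\int_0^\infty e^{sr}\tau(rv)\,dr,\qquad I_C=\prod_{v\in C}\ \prod_{s\in E(v)}I_{v,s}.$$
We have $(D_v-s)I_{v,s}=1$. The following estimate controls $\Psi I_C$.

\begin{lemma}\label{pointwise}
There is an $A>0$, and for each $N$ an $N'$, such that
$$\sum_{\delta\in P(k)\backslash G(k)}|\tau(X)h(\delta e^Yy)|\ll e^{A|X|-N|X-Y|}\|y\|^{N'}$$
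for $h\in\cS([G]_P)$, $X\in\fa_P\cap\fa^+$, $Y\in\fa^+$ and $y\in G(\A)$. Fix $v\in\fa_P\cap\fa^+$, and suppose that $X-rv\in\fa^+$ with $r\ge0$. Then the sum over $\delta\notin P_v(k)$ satisfies this bound with an additional factor $e^{-Nr}$. The implied constants are continuous seminorms of $h$.
\end{lemma}

\begin{proof}
Put $R=\|e^{-X}\delta e^Yy\|_P$. Conjugation by $e^{-X}$ keeps a compact subset of $N_P(\A)$ bounded. We can therefore choose the representative $\delta$ so that $g=e^{-X}\delta e^Y$ satisfies $\|g\|\ll R\|y\|$.

For a parabolic $Q$, let $\xi$ generate the top exterior power of $\operatorname{Lie}N_Q$, inside the exterior algebra of $\operatorname{Lie}G$. The stabilizer of the line $k\xi$ is $Q$. The weights of the representation generated by $\xi$ have the form $2\rho_Q-\beta$, with $\beta$ a sum of positive roots. If $\delta\xi$ has a non-zero component of this weight, the product formula gives
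$$\ip{2\rho_Q,Y-X}+\ip{\beta,X}\le \mathrm{const}\cdot(1+\log\|g\|).$$
Since $\ip{\beta,X}\ge0$, this bounds $\ip{2\rho_Q,Y-X}$ from above. The same argument for $g^{-1}$ bounds it from below. Using all $Q$, and the rational characters of $G$, we get $|X-Y|\ll1+\log\|g\|$. If $Q=P_v$ and $\delta\notin Q(k)$, we can take $\ip{\beta,v}>0$, and then also $r\ll1+\log\|g\|$.

Both estimates now follow from the rapid decay of $h$, because $\sum_\delta R^{-N_1}\ll(e^{|X|+|Y|}\|y\|)^{A_1}$ for suitable fixed $N_1,A_1$, by the convergence of Eisenstein series.
\end{proof}

\begin{proposition}\label{presentation}
The space $\cS_E^+([G])$ consists precisely of the sums
\begin{equation}\label{pres}
\varphi=\sum_{C\in\Sigma}\Psi I_Ch_C,\qquad h_C\in\cS([G]_{P_C}).
\end{equation}
\end{proposition}

\begin{proof}
Let $\varphi=\Psi I_Ch$. By Lemma \ref{pointwise}, it is of uniform moderate growth, and $\tilde\varphi=O(e^{-\infty\dist(\cdot,C)})$. This gives the required condition for $v\notin C$. For $v\in C$, the terms with $\delta\notin P_v(k)$ contribute $O(e^{-\infty x_v})$. The remaining $\delta$ have representatives commuting with $e^{rv}$, so on their sum $\partial_v$ acts through $D_v$. Now $p_v(D_v)I_C=I_{C'}$, where $C'$ is the facet not containing $v$, and we are back in the previous case. In the same way, with $v_C$ in place of $v$,
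\begin{equation}\label{germ}
(\Psi I_Ch-I_Ch)^\sim=O(e^{-\infty x_C}).
\end{equation}

Conversely, let $\varphi\in\cS_E^+([G])$. We argue by induction on a subfan $\Sigma'$ such that $\tilde\varphi=O(e^{-\infty\dist(\cdot,\Sigma')})$. This holds for $\Sigma'=\Sigma$, and for $\Sigma'=\{0\}$ it says that $\varphi$ is Schwartz. Let $C\ne0$ be maximal in $\Sigma'$, and let $P=P_C$.

Some non-zero polynomial $p(\partial_{v_C})$ lies in the ideal generated by the $p_v(\partial_v)$, $v\in C$. Thus $p(\partial_{v_C})\tilde\varphi=O(e^{-\infty x_C})$. We always have $x_C(Y+rv_C)\ge r-O(|Y|)$, and $x_C(Y+rv_C)=x_C(Y)+r$ if $x_C(Y)>0$. Solving this differential equation from $r=+\infty$, we find a unique function $f^\dagger$ on $G(\A)$ with
$$p(D_{v_C})f^\dagger=0,\qquad \tilde\varphi-\tilde f^\dagger=O(e^{-\infty x_C}).$$
By uniqueness along each ray, $f^\dagger$ is left $M_P(k)$-invariant and is killed by every $p_v(D_v)$, $v\in C$. It is $N_P(\A)$-invariant by approximation by the constant term.

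Let $Y$ be orthogonal to $C$ and dominant for $M_P$. If $c$ is a large constant and $r\ge c|Y|$, then $Y+rv_C$ is dominant, and both $x_C$ and $\dist(\cdot,\Sigma')$ are at least $|Y|$ there. So the exponential polynomial $r\mapsto\tilde f^\dagger(Y+rv_C,y)$ is $O(e^{-N|Y|})$ on $[c|Y|,c|Y|+1]$, for every $N$. Its exponents are fixed, so the same holds at $r=0$. This applies to derivatives as well. By reduction theory, $f^\dagger$ is Schwartz on $[G]_P$ modulo the span of $C$.

Let $(\xi_v)$ be the basis of that span dual to the generators. Choose a smooth $u$ with $u(x)=0$ for $x\le0$ and $u(x)=1$ for $x\ge1$, and put
$$f=f^\dagger\prod_{v\in C}u(\ip{\xi_v,H_P}),\qquad h=\prod_{v\in C}p_v(D_v)f.$$
All $\ip{\xi_v,H_P}$ lie in $[0,1]$ on the support of $h$. Hence $h$ is Schwartz, and $f=I_Ch$. By \eqref{germ}, the leading term attached to $\varphi'=\varphi-\Psi f$ is zero, so $\tilde\varphi'=O(e^{-\infty x_C})$. Since $\dist(\cdot,\Sigma'\smallsetminus\{C\})\ll x_C+\dist(\cdot,\Sigma')$, the induction applies to $\varphi'$.
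\end{proof}

We give $\cS_E^+([G])$ the quotient Fr\'echet topology from \eqref{pres}. Given such a presentation, the \emph{deformation} $\varphi_z$ is obtained by adding $z$ to all exponents and keeping the $h_C$.

\subsection{Regularized integrals}\label{ssreg}

Consider cones $C_1,C_2$ and functions $h_i\in\cS([G]_{P_{C_i}})$. List the generators of $C_1$, followed by those of $C_2$, as $v_1,\dots,v_n$. Two different indices with the same generator are called \emph{twins}. For $t\in\RR^n$, let $X(t)$ and $Y(t)$ be the parts of $\sum t_jv_j$ belonging to $C_1$ and $C_2$, and put
$$\cK(t)=\ip{\Psi\tau(X(t))h_1,\Psi\tau(Y(t))h_2}.$$
On functions of $t$, define $I_{j,s}\Phi(t)=\int_0^\infty e^{sr}\Phi(t+re_j)\,dr$. If $j$ belongs to $C_i$, put $I_j=\prod_{s\in E_i(v_j)}I_{j,s+z_i}$. For a set $S$ of indices, put $I_S=\prod_{j\in S}I_j$. We write $\RR_+=[0,\infty)$.

\begin{proposition}\label{regint}
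For $\Re z_1,\Re z_2\ll0$, the contribution of $(C_1,C_2)$ to $\ip{\varphi_{1,z_1},\varphi_{2,z_2}}$ is a finite sum of terms
\begin{equation}\label{terms}
R(z_1,z_2)\cdot(I_SD\cK)(0).
\end{equation}
Here $D$ is a differential operator with constant coefficients, and $R$ is a rational function whose denominator is a product of factors $s_1+s_2+z_1+z_2$, with $s_i\in E_i(v)$ for a common ray $v$. The data $R,S,D$ do not depend on the $h_i$. The function $D\cK$ and its derivatives decay faster than any exponential on translates of $\RR_+^S$, locally uniformly in the translation and with bounds continuous in the $h_i$.
\end{proposition}

\begin{proof}
Unfold the second pseudo-Eisenstein series. Every $g\in P_{C_2}(k)\backslash G(\A)$ has a representative $e^Yy$ with $\|y\|\ll\|e^{-Y}g\|_{P_{C_2}}$. Lemma \ref{pointwise} therefore gives, with a new $A$,
$$\cK(t)\ll e^{A|t|-N|X(t)-Y(t)|}\qquad(t\in\RR_+^n).$$
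Let $j,j'$ be twins and $Q=P_{v_j}$. The terms with $\delta\in Q(k)$ add up to the pairing of $\Psi^Q\tau(X)h_1$ and $\Psi^Q\tau(Y)h_2$ on $[G]_Q$, which is killed by $\partial_j+\partial_{j'}$. Derivatives and translations in $t$ can be absorbed in the $h_i$. So the second part of the lemma gives
$$(\partial_j+\partial_{j'})\cK(t)\ll e^{A|t|-N|X(t)-Y(t)|-Nt_j}\qquad(t\in\RR_+^n).$$

The contribution in question is $(I_1\cdots I_n\cK)(0)$. Put $\mu_j=-\partial_j$. On functions with derivatives $O(e^{A|t|})$ on $\RR_+^n$, the operator $I_j$ is inverse to $p_j(\mu_j)$, where $p_j$ has the deformed exponents as its roots. For twins, the polynomials $p_j(x)$ and $p_{j'}(-x)$ are coprime over $\CC(z_1,z_2)$. Hence
$$1=a\,p_j(\mu_j)+b\,p_{j'}(\mu_{j'})+c\,(\mu_j+\mu_{j'}),$$
for polynomials $a,b,c$ in $\mu_j,\mu_{j'}$ whose coefficients have the resultant as denominator. It follows that
$$I_jI_{j'}=aI_{j'}+bI_j+c\,(\mu_j+\mu_{j'})I_jI_{j'}.$$
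Doing this for all twins, we obtain terms \eqref{terms} in which $D$ is divisible by $\partial_j+\partial_{j'}$ whenever both twins lie in $S$. As $C_1\cap C_2$ is a common face, on $\RR_+^S$ we have
$$|t|\ll|X(t)-Y(t)|+\sum_{\text{twins }j,j'\in S}t_j,$$
because the right hand side is homogeneous and vanishes only at $0$. The decay follows.
\end{proof}

Thus $\ip{\varphi_{1,z_1},\varphi_{2,z_2}}$ has a meromorphic continuation to $\CC^2$, which we mark with a star. For a non-critical pair it is holomorphic at $(0,0)$, and its value there defines $\ip{\varphi_1,\varphi_2}^*$.

This value is independent of the presentations. Indeed, by Lemma \ref{pointwise} the integral $\ip{\varphi_1,\varphi_{2,z}}$ converges for $\Re z\ll0$, and it does not involve the presentation of $\varphi_1$. The same argument applies to $\varphi_2$. The pairing is continuous and invariant by construction.

\section{Spectral decomposition on a vector space}\label{secmodel}

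No automorphic forms appear in this section. All constructions are linear, with uniform estimates. So if the given functions depend continuously and bilinearly on a pair of vectors, with uniform degrees and orders of growth, then so do the functions that we construct. We will not repeat this.

\subsection{Packets}\label{sspackets}

Let $V$ be a real vector space. A polynomial $p$ on $V_\CC^*$ acts on functions on $V$ as the operator $p(\partial)$ which multiplies $e^{\ip{x,\cdot}}$ by $p(x)$.

Let $c\in V^*$. A distribution $T$ on $c+iV^*$ is \emph{rapidly decreasing} if there is an $N$ such that, for every $b$,
$$|T(\psi)|\ll_b\max_{|\gamma|\le N}\ \sup_x\,(1+|x|)^{-b}|\partial^\gamma\psi(x)|.$$
The formula $\Phi(\zeta)=T(e^{\ip{\cdot,\zeta}})$ identifies these distributions with the smooth functions all of whose derivatives are $O((1+|\zeta|)^Ne^{\ip{c,\zeta}})$, for one $N$. We call such a function \emph{tempered at $c$}.

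It is a \emph{packet on the flat $\cL$ at $c$} if, moreover, it is killed by a power of the ideal of $\cL$. Equivalently, $T$ is supported on $\cL$. Such a packet is zero unless $c\in\Re\cL$.

\begin{lemma}\label{division}
Let $\Phi$ be a packet on $\cL$ at both $c_0$ and $c_1$, which may be equal. Let $\ell$ be an affine form with $\Re\ell(c_0)\cdot\Re\ell(c_1)\ge0$. Then $\Phi=\ell(\partial)\Theta$ for a packet $\Theta$ on $\cL$ at both $c_0$ and $c_1$.
\end{lemma}

\begin{proof}
After multiplying by an exponential, we may assume that $\cL$ is a linear subspace, $c_0=0$ and $c_1\in\cL$. Write $V=V'\oplus V''$, where $V''$ is the annihilator of $\cL$. A packet at both points is a polynomial on $V''$ whose coefficients are functions $\phi$ on $V'$ with derivatives
$$O\big((1+|\zeta|)^N\min(1,e^{\ip{c_1,\zeta}})\big).$$

Write $\ell(\partial)=a+\partial_{\zeta'}+\partial_{\zeta''}$ accordingly. If $a=0$ and $\zeta'=0$, integrate the polynomial. Otherwise, since $\partial_{\zeta''}$ is nilpotent, a finite geometric series reduces us to finding a right inverse of $a+\partial_{\zeta'}$ on the coefficients. We may assume that $\zeta'\neq0$ and, changing the sign of $\ell$, that $a_0=\Re a$ and $a_1=\Re a+\ip{c_1,\zeta'}$ are non-negative.

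If they are not both zero, take $\int_0^\infty e^{-ar}\phi(\zeta-r\zeta')\,dr$. The required bound follows from
$$\min(e^{-a_0r},e^{x-a_1r})\le\min(1,e^x)\cdot\min(1,e^{|x|-r\max(a_0,a_1)}),\qquad x=\ip{c_1,\zeta}.$$
If both are zero, take the same integral from $0$ to $\xi(\zeta)$, where $\xi$ is a linear form with $\xi(\zeta')=1$.
\end{proof}

\begin{lemma}\label{split}
Let $\Phi$ be a packet on $\cL$ at $c$. Suppose that it is killed by a product $p$ of affine forms, with $p|_\cL\ne0$. Then $\Phi$ is a sum of packets at $c$ on the smaller flats $\cL\cap\{\ell=0\}$, for $\ell$ dividing $p$.
\end{lemma}

\begin{proof}
Write $p=p_1p'$, where $p_1$ collects the factors with a given zero set $\cL_1$ on $\cL$. Then $p'(\partial)\Phi$ is a packet on $\cL_1$, or zero if $\cL_1$ is empty. By Lemma \ref{division}, it equals $p'(\partial)\Phi_1$ for a packet $\Phi_1$ on $\cL_1$. Now $p'$ kills $\Phi-\Phi_1$, and we use induction on the number of factors.
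\end{proof}

\subsection{Tame functions}

From now on $V=\fa\times\RR^n$, with coordinates $\zeta=(Z,t)$. The dual coordinates $x=(\lambda,\mu)$ are normalized by $\ip{x,\zeta}=\ip{\lambda,Z}-\mu\cdot t$.

Fix a finite set $\cH$ of affine forms. Let $\fL$ be the set of flats cut out by elements of $\cH$ on which the projection to $\lambda$ is injective. We list $\fL$ in order of non-decreasing dimension. For $\cL\in\fL$ and $d\in\RR^n$, let $c_\cL(d)$ be the point of $\Re\cL$ that minimizes $\frac12|\lambda|^2-\mu\cdot d$. It is an affine function of $d$.

\begin{definition}
A function $\Phi$ on $V$ is \emph{tame at $d$} if $\Phi=\sum_{\cL\in\fL}\Phi_\cL$, where $\Phi_\cL$ is a packet on $\cL$ at $c_\cL(d)$.
\end{definition}

Two observations will be used repeatedly. If $\cL'\subset\cL$ and $c_\cL(d)\in\Re\cL'$, then $c_{\cL'}(d)=c_\cL(d)$; thus Lemma \ref{split} produces packets with the correct centers. Also, finitely many packets on flats of $\fL$ which do not contain $\cL$ are killed by some product of elements of $\cH$ that is non-zero on $\cL$.

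\begin{lemma}\label{unique}
Let $\Phi=\sum\Phi_\cL$ be tame at $d$.
\begin{enumerate}
\item For each $c$, the sum of the $\Phi_\cL$ with $c_\cL(d)=c$ depends only on $\Phi$.
\item If $\ell\in\cH$ and $\ell(\partial)\Phi=0$, then $\Phi$ has such a decomposition involving only flats contained in $\{\ell=0\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (2), let $\cL$ be the last flat which occurs and is not contained in $\{\ell=0\}$. No other flat which occurs contains $\cL$. Choose a product $p$, non-zero on $\cL$, which kills all the other packets. Then $p\ell$ kills $\Phi_\cL$, and Lemma \ref{split} replaces $\Phi_\cL$ by packets on smaller flats with the same center. Repeat.

For (1), suppose that $\Phi=0$, and run this procedure with $\ell=1$. It ends with no packets, and it never changes the sum of those with a given center.
\end{proof}

For $n=0$ this says that a spectral distribution is determined by its values on exponentials, hence also by its values on Paley--Wiener functions.

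\subsection{Convexity}

Consider a segment in $\RR^n$. Subdivide it by consecutive points $d_0,\dots,d_q$ so that no function $d\mapsto\Re\ell(c_\cL(d))$, with $\ell\in\cH$ and $\cL\in\fL$, takes both signs on any $[d_j,d_{j+1}]$. Let $B_j$ be the space of sums $\sum\Phi_\cL$ in which each $\Phi_\cL$ is a packet on $\cL$ at \emph{both} $c_\cL(d_j)$ and $c_\cL(d_{j+1})$.

\begin{proposition}\label{convex}
If $\Phi$ is tame at $d_0$ and at $d_q$, then $\Phi\in B_j$ for every $j<q$. In particular, it is tame at every point of the segment.
\end{proposition}

\begin{proof}
We prove the following statement: \emph{if $\Phi_i$ is tame at $d_i$ and $\sum_{i=0}^q\Phi_i=0$, then $\sum_{i\le j}\Phi_i\in B_j$ for every $j<q$.} The proposition is the case $\Phi_0=-\Phi_q=\Phi$, with the other terms zero.

We use induction on the last flat $\cL$ that occurs in the given decompositions. Choose a product $p$ of elements of $\cH$, non-zero on $\cL$, which kills the packets on all earlier flats. Then
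$$\Omega_j:=\sum_{i\le j}p(\partial)\Phi_{i,\cL}=-\sum_{i>j}p(\partial)\Phi_{i,\cL}.$$
The points $c_i=c_\cL(d_i)$ lie in order on a segment. Where $\ip{c_q-c_0,\zeta}\ge0$, the first expression bounds $\Omega_j$ and its derivatives by a polynomial times $e^{\ip{c_j,\zeta}}$. Where $\ip{c_q-c_0,\zeta}\le0$, the second bounds them by a polynomial times $e^{\ip{c_{j+1},\zeta}}$. In each case this is the smaller of the two exponentials. So $\Omega_j$ is a packet at both $c_j$ and $c_{j+1}$.

By Lemma \ref{division}, $\Omega_j=p(\partial)\Theta_j$ for a packet $\Theta_j$ on $\cL$ at both points. Put $\Theta_{-1}=\Theta_q=0$, and
$$\Phi_i'=\Phi_i-\Theta_i+\Theta_{i-1}.$$
Then $\Phi'_i$ is tame at $d_i$, and $\sum\Phi_i'=0$. The packet of $\Phi_i'$ on $\cL$ is killed by $p$, so Lemma \ref{split} replaces it by packets on smaller flats. By induction, $\sum_{i\le j}\Phi_i'\in B_j$. Adding $\Theta_j$ gives the claim.
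\end{proof}

\subsection{Integration along a ray}

\begin{proposition}\label{ray}
Let $\Phi$ be tame at every $d\in\RR_+^n$, and let $\ell=\mu_j-s\in\cH$. Suppose that $\Phi(Z,t+re_j)$ and its derivatives decay faster than any exponential as $r\to+\infty$, locally uniformly in $(Z,t)$. Then $\Theta=I_{j,s}\Phi$ is tame at every $d\in\RR_+^n$.
\end{proposition}

\begin{proof}
Fix $d$, and let $d'=d+r_0e_j$. If $\ell$ is not constant on $\cL$, then $\Re\ell(c_\cL(d'))$ is an affine function of $r_0$ with positive slope. Choose $r_0>0$ so large that all these numbers are positive, and decompose $\Phi$ at $d'$.

The packets with $\Re\ell(c_\cL(d'))>0$ are $O(e^{-(\Re s+\delta)r})$ along the ray, for some $\delta>0$. So is $\Phi$, and hence so is the sum of the other packets. On their flats $\mu_j$ is constant, so that sum is an exponential polynomial in $r$ whose exponents have real part at least $-\Re s$. It must vanish. We can apply $I_{j,s}$ to the remaining packets one at a time, and we conclude that $\Theta$ is tame at $d'$.

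Subdivide the segment from $d_0=d$ to $d_q=d'$ as above, and assume that $\Theta$ is tame at $d_{i+1}$. By Proposition \ref{convex} and Lemma \ref{division}, $\Phi=\ell(\partial)\Theta'$ with $\Theta'\in B_i$. Since also $\Phi=\ell(\partial)\Theta$, the difference $\Theta-\Theta'$ is killed by $\ell$. It is tame at $d_{i+1}$, so by Lemma \ref{unique} it has a decomposition on flats where $\mu_j=s$. The centers of such flats do not move along our segment. Hence $\Theta-\Theta'$, and therefore $\Theta$, is tame at $d_i$. Descending induction finishes the proof.
\end{proof}

\section{Spectral decomposition in arbitrary rank}

\subsection{Preparation: the theorem of Langlands}\label{ssLanglands}

A cuspidal datum is a conjugacy class of pairs $(M_R,\sigma)$, where $\sigma$ is a cuspidal representation of $M_R(\A)$ on which $e^{\fa_R}$ acts trivially. Let $\cD_Q\subset\cS([G]_Q)$ be the span of the functions $\Psi_R^Q(\beta(H_R)\phi)$, for $R\subset Q$. Here $\phi$ is a $K$-finite cusp form on $[G]_R$ fixed by $\tau(\fa_R)$, and $\check\beta(\lambda)=\int_{\fa_R}\beta(X)e^{-\ip{\lambda,X}}dX$ is a Paley--Wiener function.

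The space $\cD_Q$ is graded by cuspidal data. It is dense in $\cS([G]_Q)$, by \cite[I.3.4]{MW} and the Hahn--Banach theorem. An element $m\in\cM$ acts on it by multiplying $\check\beta$. Put $m^\vee(\lambda)=m(-\lambda)$.

We use Langlands' theorem in the following form; see \cite[Chapter 7]{Lan} and \cite[III.2, V.3.13, VI.1--2]{MW}.

\begin{itemize}
\item The discrete spectrum of $e^{\fa_P}\backslash[M_P]$ is a sum of subspaces $\pi$. Each is spanned by iterated residues of the cuspidal Eisenstein series of one datum, at conjugates of one point $\nu_\pi$ under the Weyl group of $M_P$. The points $\nu_\pi$ are real, orthogonal to $\fa_P$, and bounded in terms of $G$. We put $L_\pi=\nu_\pi+\fa_{P,\CC}^*$.

\item For a given datum, level and $K_\infty$-type, the corresponding subspace of the sum of the representations induced from the $\pi$ is finite-dimensional.

\item The pairing of $F_1,F_2\in L^2([G]_Q)$ is the total mass of a sum of measures $\Pl_\pi(F_1,F_2)$ on the $L_\pi^\temp$, for $P\subset Q$. Their total variations add up to at most $\|F_1\|\,\|F_2\|$. The action of $m$ on $\cD_Q$ is well defined, and is that of the spectral multiplier $m(\lambda)$. Thus
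\begin{equation}\label{plm}
\Pl_\pi(mF_1,F_2)=m\cdot\Pl_\pi(F_1,F_2)=\Pl_\pi(F_1,m^\vee F_2).
\end{equation}
Likewise, $D_X$ is the multiplier $\ip{\lambda,X}$, for $X\in\fa_Q$.

\item For functions of sufficient decay, $\Pl_\pi$ has the density
$$A_\pi(\lambda;F_1,F_2)=\mathrm{const}\cdot\sum_e\ip{F_1,\cE(\bar e,\nu_\pi-\lambda)}\,\ip{\cE(e,\lambda-\nu_\pi),F_2}.$$
Here $e$ runs over an orthonormal basis of the representation induced from $\pi$, and $\cE$ is the Eisenstein series on $[G]_Q$. For $K$-finite $e$, its poles lie on a locally finite union of root hyperplanes which do not meet the unitary axis.
\end{itemize}

On any $L^\temp$ we use Euclidean measure divided by $(2\pi)^{\dim L}$; this fixes the constant, which depends only on $P$ and $Q$. The usual computation with the Casimir operator shows that the multiplier $1+|\lambda|^2$ is bounded by a Sobolev norm of order two.

For $\kappa\in\fa_Q^*$, write $e^\kappa$ for the function $e^{\ip{\kappa,H_Q}}$. Multiplication by it transports all these statements to the pairing between $e^\kappa L^2$ and $e^{-\kappa}L^2$, with the measures translated by $\kappa$.

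Call a set $\fX$ of cuspidal data \emph{of finite type} if only finitely many subspaces $L_\pi$ occur for it at our level.

\begin{lemma}\label{finitetype}
A single cuspidal datum is of finite type. For the groups of Theorem \ref{mainGL}, so is the set of all cuspidal data.
\end{lemma}

\begin{proof}
For a single datum, the representations induced from the $\pi$ have bounded infinitesimal characters, because the $\nu_\pi$ are bounded. The norm of a lowest $K_\infty$-type of an irreducible representation is bounded in terms of its infinitesimal character \cite[Chapters 5--6]{Vo}. So each of these representations contains a $K_\infty$-type from a fixed finite set, and there are finitely many $\pi$. The second assertion follows from the classification of the residual spectrum in \cite{MW89}.
\end{proof}

\subsection{Multipliers}\label{ssmult}

\begin{lemma}\label{seminorms}
Let $Q\subset P$, and let $v\in\fa_Q$ be positive on the simple roots of $M_P$ that are not roots of $M_Q$.
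\begin{enumerate}
\item Given $N$, for $r$ large and $\kappa\in rv+\fa_P^*$, the map $F\mapsto e^\kappa F_Q$ is continuous from $\cS([G]_P)$ to the space of functions whose derivatives are all $O(\|g\|_Q^{-N})$.
\item The resulting seminorms $\|e^\kappa(uF)_Q\|_{L^2}$, with $u\in U(\mathfrak g_\infty)$ and $Q$ equal to $P$ or maximal in $P$, define the topology of $\cS([G]_P)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $H\in\fa$, put $b(H)=|H_P|+\max_\varpi\max(0,\ip{\varpi,H})$, where $H_P$ is the projection to $\fa_P$ and $\varpi$ runs over the fundamental weights of $M_P$. By reduction theory, $F_Q(g)$ and its derivatives are $O(e^{-N'b(H(g))})$ for all $N'$. If $H\ne0$ is dominant for $M_Q$ and $b(H)=0$, then $\ip{v,H}<0$. By homogeneity, $\ip{v,H}\le-c|H|+c'b(H)$ on the $M_Q$-dominant cone, for some $c,c'>0$. Applying this on a Siegel set of $[G]_Q$ gives (1).

For (2), let $g$ lie in a Siegel set of $[G]_P$, and put $H=H(g)$. By Sobolev's lemma, the seminorms with $Q=P$ bound the derivatives of $F$ by $e^{\ip{\rho-\kappa_0,H}}$, for every $\kappa_0\in\fa_P^*$. Let $\alpha$ be the simple root of $M_P$ that is largest on $H$, and let $Q$ be the corresponding maximal parabolic of $P$. By \cite[I.2.10]{MW}, the derivatives of $F-F_Q$ satisfy this bound with an additional factor $e^{-N\ip{\alpha,H}}$. By Sobolev's lemma on $[G]_Q$, those of $F_Q$ satisfy it with an additional factor $e^{-N\ip{\varpi_\alpha,H}}$. Both $\ip{\alpha,H}$ and $\ip{\varpi_\alpha,H}$ are at least $c|H-H_P|-O(1)$, which gives the rapid decay of $F$.
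\end{proof}

\begin{proposition}\label{multipliers}
The action of $\cM$ on $\cD_P$, and the projections $F\mapsto F_\fX$ onto sets of cuspidal data, extend continuously to $\cS([G]_P)$. They commute with $G(\A)$, $\tau$ and $\Psi$. For every continuous seminorm $\mathfrak n$ there is a strip $B$, and for every $N$ a continuous seminorm $\mathfrak n'$, such that for all $m$ and $\fX$,
\begin{equation}\label{multbound}
\mathfrak n(mF_\fX)\le\mathfrak n'(F)\,\sup_{\lambda\in B}\,(1+|\lambda|)^{-N}|m(\lambda)|.
\end{equation}
The sum $\sum_\chi F_\chi$ converges unconditionally to $F$.
\end{proposition}

\begin{proof}
For $F\in\cD_P$ and $F'\in\cD_Q$,
$$\ip{(mF)_Q,F'}=\ip{F,m^\vee\Psi_Q^PF'}=\ip{F,\Psi_Q^Pm^\vee F'}=\ip{F_Q,m^\vee F'}.$$
So $(mF)_Q$ is obtained from $F_Q$ by the spectral multiplier $m$ on $e^{-\kappa}L^2([G]_Q)$, for $\kappa$ as in Lemma \ref{seminorms}. The same holds for the projections. On those spaces, the estimate follows from \S\ref{ssLanglands}. Lemma \ref{seminorms} then gives \eqref{multbound} on $\cD_P$. The other assertions follow by density and equicontinuity.
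\end{proof}

These operators act on $\cS_E^+([G])$ through the $h_C$ in \eqref{pres}. Pairing with Schwartz functions shows that the result is independent of the presentation.

For $v\in\fa_P$, we have the identity
\begin{equation}\label{integral}
\prod_{w\in W}\big(D_v-\ip{w\lambda,v}\big)=0\qquad\text{on }\cS([G]_P).
\end{equation}
Its left hand side is a polynomial in $D_v$ with coefficients in $\cM$. It vanishes on $\cD_P$, because $D_v$ multiplies $\check\beta$ by $\ip{\lambda,v}$.

\subsection{Tameness of the kernel}

Return to the notation of \S\ref{ssreg}, and assume that $h_1=h_{1,\fX}$ with $\fX$ of finite type. Put
$$m_Z(\lambda)=\frac1{|W|}\sum_{w\in W}e^{\ip{w\lambda,Z}},\qquad \cK(Z,t)=\ip{m_Z\Psi\tau(X(t))h_1,\Psi\tau(Y(t))h_2}.$$
Let $\bar v_j=v_j$ for the indices of $C_1$, and $\bar v_j=-v_j$ for those of $C_2$. We take $\cH$ to consist of
\begin{itemize}
\item real affine forms in $\lambda$ that cut out the finitely many subspaces $wL_\pi$;
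\item the forms $\mu_j-\ip{w\lambda,\bar v_j}$;
\item the forms $\mu_j-s$, where $j$ belongs to $C_i$ and $s\in E_i(v_j)$.
\end{itemize}

\begin{proposition}\label{kerneltame}
The function $\cK$ is tame at every $d\in\RR_+^n$.
\end{proposition}

\begin{proof}
By Proposition \ref{convex}, it suffices to treat $d=0$, and $d=re_j$ with $r$ large. In the first case put $Q=G$ and $\kappa=0$. In the second put $Q=P_{v_j}$ and $\kappa=r\bar v_j$, and unfold to $[G]_Q$ the pseudo-Eisenstein series to which $j$ belongs; the other one is replaced by its constant term. In both cases
$$\cK(Z,t)=\ip{m_ZF_1(t),F_2(t)}_{[G]_Q}.$$
By Lemma \ref{seminorms}, $F_1$ and $F_2$ are smooth functions of $t$ with values in the smooth vectors of $e^\kappa L^2$ and $e^{-\kappa}L^2$, respectively.

Therefore $\cK$ is the average over $W$, in the variable $Z$, of a finite sum of functions
$$\Phi(Z,t)=\int_{\kappa+L^\temp}e^{\ip{\lambda,Z}}\,d\Pl_t(\lambda),\qquad \Pl_t=\sum_{\pi:\,L_\pi=L}\Pl_\pi(F_1(t),F_2(t)).$$
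The measure $\Pl_t$ and its derivatives in $t$ have moments of all orders. By \eqref{plm} and \eqref{integral},
\begin{equation}\label{ode}
\prod_{w\in W}\big(-\partial_{t_i}-\ip{w\lambda,\bar v_i}\big)\Pl_t=0\qquad(1\le i\le n).
\end{equation}
If $d=re_j$, then $v_j\in\fa_Q$, and the equation for $i=j$ holds with the single factor $w=1$. We use it in that form.

Solving \eqref{ode}, we get a finite sum
\begin{equation}\label{solved}
\Pl_t=\sum_\gamma\omega_\gamma(\lambda,t)\,\partial_t^\gamma\Pl_t\big|_{t=0},
\end{equation}
where each $\omega_\gamma$ is a product of fundamental solutions of the $n$ equations. The real parts of their characteristic roots are constant on $\kappa+L^\temp$. Split each solution according to these real parts. The projections are polynomials in $\partial_{t_i}$ whose coefficients grow polynomially in $\lambda$, because roots in different groups stay apart. By Duhamel's formula, the part belonging to a real part $\mu_i^0$ is bounded by $e^{-\mu_i^0t_i}$ times a polynomial in $|\lambda|$ and $|t_i|$. The same holds for its derivatives, with bounded degree in $|t_i|$.

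Thus $\Phi$ is a sum of packets on $L\times\CC^n$ at points $(c_L+\kappa,\mu^0)$, each satisfying the equations \eqref{ode}. Lemma \ref{split} breaks them into packets on graphs
$$\cL=\{(\lambda,\mu):\ \lambda\in L,\ \mu_i=\ip{w_i\lambda,\bar v_i}\text{ for all }i\}\in\fL,$$
with $w_j=1$ if $d=re_j$. On $\Re\cL$ the function to be minimized is $\frac12|\lambda|^2-\ip{\lambda,\kappa}$. As $\kappa$ lies in the direction of $L$, the minimum is at $\lambda=c_L+\kappa$. So each non-zero packet is centered at $c_\cL(d)$. Averaging over $W$ preserves this property.
\end{proof}

\subsection{Plancherel decomposition, and variation with the exponent}

\begin{theorem}\label{variation}
Let $E_1,E_2$ be arbitrary, let $\fX$ be of finite type, and fix $b\ge0$ and $l\in\mathbb Z$. Let $\varphi_1,\varphi_2$ be given with presentations \eqref{pres}. There is a unique $W$-invariant spectral distribution $\cJ_\fX^{(l)}$ such that, for every $m\in\cM$, the coefficient of $z^l$ in the Laurent expansion at $z=0$ of
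$$\ip{m(\varphi_{1,bz})_\fX,\varphi_{2,z}}^*$$
is $\cJ_\fX^{(l)}(m)$. As a function of the two presentations, it has properties (2) and (3) of Theorem \ref{main}.
\end{theorem}

\begin{proof}
Denote the coefficient by $T(m)$. We may consider one pair of cones. Apply Proposition \ref{regint} to $m_Zh_{1,\fX}$ and $h_2$. Since $\frac{d}{ds}I_{j,s}=I_{j,s}^2$, the function $Z\mapsto T(m_Z)$ is a finite linear combination of functions $\Theta(Z,0)$, where $\Theta$ is obtained from some $D\cK$ by applying operators $I_{j,s}$ with $j\in S$ and $\mu_j-s\in\cH$.

By Proposition \ref{kerneltame}, $D\cK$ is tame on $\RR_+^n$. It decays faster than any exponential along $\RR_+^S$, and the operators $I_{j,s}$ preserve this decay. By Proposition \ref{ray}, $\Theta$ is tame at $0$.

Restricting to $t=0$ turns a packet on $\cL$ at $c_\cL(0)$ into a packet on its projection $L$ at $c_L$. We obtain a spectral distribution $\cJ$, continuous in $(h_1,h_2)$, with
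$$T(m_Z)=\cJ(e^{\ip{\cdot,Z}}).$$
All flats that arise lie in graphs $\mu_j=\ip{w_j\lambda,\bar v_j}$, on which the forms $\mu_j-s$ become the forms \eqref{charged}. The other elements of $\cH$ are real and independent of the exponents. This proves (3).

By Lemma \ref{unique}, the last identity determines $\cJ$. So $\cJ$ is $W$-invariant, and $T(m_Z)=\cJ(m_Z)$. A Paley--Wiener function $m\in\cM$ is an integral of the $m_Z$ against a function that decays faster than any exponential. A general $m\in\cM$ is the limit of $me^{\delta\ip{\lambda,\lambda}}$ as $\delta\to0^+$, in the seminorms of \eqref{multbound} with $N$ large. Hence $T(m)=\cJ(m)$ for all $m$. Invariance under $G(\A)$, and compatibility with multipliers, follow from uniqueness.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, parts (1)--(3)]
Take $\fX=\{\chi\}$, which is of finite type by Lemma \ref{finitetype}, and $l=0$. For a non-critical pair, $T(m)$ depends only on $\varphi_1$ and $\varphi_2$. By uniqueness, so does $\cJ_\chi=\cJ_\chi^{(0)}$, and it is continuous for the quotient topology. The numerical series in (1) converges unconditionally by Proposition \ref{multipliers}, hence absolutely.
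\end{proof}

\begin{remark}
If the $h_C$ are allowed to depend holomorphically on $z$, each Laurent coefficient is a finite sum of those in Theorem \ref{variation}. With $b=0$, this includes the deformation used to compute the non-invariant Selberg trace formula in \cite[\S4.3]{Sa17}.
\end{remark}

\section{Explicit form of the terms}

We fix $\chi$, take $b=1$ in Theorem \ref{variation}, and assume that the presentations are $K$-finite. Only finitely many $\pi$ and basis vectors $e$ then matter.

\subsection{Residues of the Plancherel integrand}\label{ssres}

Put
$$R_i(\lambda,z)=\prod_v\ \prod_{s\in E_i(v)}\ \prod_{w\in W}\big(\ip{w\lambda,v}-s-z\big).$$
By \eqref{integral}, the innermost product, acting on $\cS([G]_P)$ with $v\in\fa_P$, is divisible by $D_v-s-z$. Hence $R_i\varphi_{i,z}$ is a Schwartz function, polynomial in $z$. Define
$$A_\pi(\lambda,z)=\frac{A_\pi(\lambda;R_1\varphi_{1,z},R_2\varphi_{2,z})}{R_1(\lambda,z)R_2(-\lambda,z)}.$$
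For $\Re z\ll0$ the $\varphi_{i,z}$ are square integrable, and this is their Plancherel density. To symmetrize, replace each $\pi$ by $|W|$ copies, with subspaces $wL_\pi$ and integrands $|W|^{-1}A_\pi(w^{-1}\lambda,z)$. We keep the same notation for them.

Each polar hyperplane of $A_\pi$ has a preferred equation $\ell$, up to a positive scalar. For the denominators, it is a form \eqref{charged} minus $z$. For the poles of Eisenstein series, we require $\Re\ell>0$ on $L_\pi^\temp$. So all these forms have positive real part on $L_\pi^\temp$ when $\Re z\ll0$.

In particular, no non-trivial linear combination of them with non-negative coefficients vanishes identically in $(\lambda,z)$. Given finitely many of the forms, it follows that for small $z\ne0$,
\begin{equation}\label{pointed}
\text{the gradients of those vanishing at any one point lie in an open half-space.}
\end{equation}

We recall the residue of Jeffrey and Kirwan \cite{JK,BV}. Let $U$ be a Euclidean space. Consider affine forms $\ell_j$ vanishing at a point of $U_\CC$, with gradients $y_j$ in an open half-space, and let $\eta\in U$ be generic. There is a unique linear functional on germs with poles along the $\ell_j$ which acts as follows on $g\prod_{j\in B}\ell_j^{-n_j}$, for $g$ holomorphic and $(y_j)_{j\in B}$ linearly independent. If these vectors form a basis and $\eta$ lies in the cone they span, it is
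\begin{equation}\label{JK}
|\det(y_j)_{j\in B}|^{-1}\prod_{j\in B}\Res_{\ell_j=0},
\end{equation}
computed in the coordinates $\ell_j$. Otherwise it is zero.

Fix a generic $\varepsilon\in\fa^*$, and let $\varepsilon_L$ be its orthogonal projection to the direction of $L$. Let $L\subset L_\pi$ be an intersection of polar hyperplanes at $z=0$, possibly $L_\pi$ itself. Let $U$ be its normal space in $L_\pi$, and put
$$\eta=(c_L+\delta\varepsilon_L)-(c_{L_\pi}+\delta\varepsilon_{L_\pi})\in U,\qquad\delta>0\text{ small}.$$
For generic $\lambda\in L$ and small $z\ne0$, add up the Jeffrey--Kirwan residues of $\psi A_\pi(\cdot,z)$ at the points of $\lambda+U_\CC$ near $\lambda$. The coefficient of $z^l$ in the result is, by definition, $\Res_L(\psi A_\pi)(\lambda)$. For all other $L$ we put $\Res_L=0$. We can write
$$\sum_\pi\Res_L(\psi A_\pi)=\sum_\gamma j_{L,\gamma}\cdot\partial^\gamma\psi,$$
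with finitely many derivatives normal to $L$, and with meromorphic functions $j_{L,\gamma}$ on $L$.

\begin{theorem}\label{explicit}
For every $c\in\fa^*$ and $\psi\in C_c^\infty(c+i\fa^*)$,
\begin{equation}\label{explicit-eq}
\cJ_\chi^{(l)}(\psi)=\sum_{L:\,c_L=c}\ \sum_\gamma\ \lim_{\delta\to0^+}\int_{L^\temp}j_{L,\gamma}(\lambda+\delta\varepsilon_L)\,\partial^\gamma\psi(\lambda)\,d\lambda,
\end{equation}
and the sum is finite. For a non-critical pair and $l=0$, each $j_{L,\gamma}$ depends only on $(\varphi_1,\varphi_2)$, and is a meromorphic family of invariant bilinear forms on $K$-finite vectors.
\end{theorem}

This is the precise form of Theorem \ref{main}(4). We prove it after two lemmas.

\subsection{Bounds on vertical strips}

\begin{lemma}\label{killpoles}
For every $\lambda_0\in\fa_\CC^*$ there is a $q\in\cM$ with $q(\lambda_0)\ne0$ and the following property. Each $qA_\pi(\cdot,z)$ is a Paley--Wiener function on $L_\pi$, polynomial in $z$, divided by a finite product of equations of polar hyperplanes.
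\end{lemma}

\begin{proof}
Call an entire function \emph{moderate} if it has polynomial growth in strips. This class is stable under differentiation and restriction, and under division by an affine form when the quotient is entire.

By a theorem of M\"uller \cite[\S5]{Mu89}, a rank-one cuspidal intertwining operator, for a fixed datum and $K$-type, is a quotient of entire functions of finite order. Multiplication by $\exp(x^{4N+2})$, with $N$ large, makes an entire function of finite order moderate. So there is a moderate function $q_1$ of one variable, with $q_1(0)\ne0$, whose product with each of the finitely many operators for $\chi$ and its dual is moderate.

Put $q_2(\lambda)=\prod_\beta q_1(\ip{\lambda,\beta})$, where $\beta$ runs over all $W$-conjugates of the coroots in $\fa_R$, for the parabolics $R$ belonging to $\chi$. This function is even and $W$-invariant. Factoring into rank-one operators shows that $q_2(\lambda)M(w,\lambda)$ is moderate for every cuspidal intertwining operator $M(w,\lambda)$ under consideration.

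Let $\cE$ be a cuspidal Eisenstein series for these data. Its poles are those of its cuspidal components \cite[I.4.10]{MW}, so $q_2\cE$ is entire. Langlands' formula \cite[\S4]{Ar80} expresses the pairing of two truncated cuspidal Eisenstein series as a finite sum of pairings of intertwining operators, multiplied by exponentials and divided by linear forms. Apply it on each $M_P$, and divide. We find that $q_2\Lambda^{T,P}\cE_P$ is moderate, with values in the square integrable functions on $\{H_P=0\}\subset[G]_P$. Now use Arthur's identity \cite[Lemma 1.5]{Ar80},
$$\cE=\sum_P\Psi_P^G\big(\mathbf 1_P(H_P-T)\,\Lambda^{T,P}\cE_P\big),$$
where $\mathbf 1_P$ is the indicator function of the positive chamber of $\fa_P$. Together with Lemma \ref{seminorms}(1), it shows that $q_2\ip{\cE,F}$ is moderate for every $F\in\cS([G])$.

Remove a polynomial factor from $q_1$, so that the corresponding product $q_3$ vanishes neither at $\lambda_0$ nor at any $\nu_\pi$. Then $\ip{\cE,F}$ is a moderate function divided by $q_3$ and by affine forms. The Eisenstein series attached to $\pi$ and its dual are iterated residues of cuspidal ones. So their pairings with $F$ are moderate functions divided by affine forms and by a fixed power $q_3^N$. Take $q=q_3^{2N}e^{\ip{\lambda,\lambda}}$, and cancel the affine forms that are not poles.
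\end{proof}

\subsection{Shifting the contour}

The next statement is a form of Langlands' combinatorial lemma.

\begin{lemma}\label{shift}
Let $\ell_1,\dots,\ell_r$ be affine forms on a flat $\Lambda\subset\fa_\CC^*$, with linearly independent gradients $y_j$. Let $F$ be a Paley--Wiener function divided by powers of the $\ell_j$, and let $o\in\Re\Lambda$ be generic. For a set $B$ of indices, put $\Lambda_B=\bigcap_{j\in B}\{\ell_j=0\}$, and let $o_B$ be the point of $\Re\Lambda_B$ nearest to $o$. Then the integral of $F$ over a vertical contour on which all $\Re\ell_j>0$ equals
$$\sum_B\ \int_{\lambda\in\Lambda_B,\ \Re\lambda=o_B}\Res_BF\,d\lambda.$$
The sum is over those $B$ for which $o_B-o$ lies in the cone spanned by $(y_j)_{j\in B}$, and $\Res_B$ is the operator \eqref{JK} in the directions normal to $\Lambda_B$.
\end{lemma}

\begin{proof}
Write $o_B-o=\sum_{j\in B}a_jy_j$, so that $|o_B-o|^2=-\sum a_j\Re\ell_j(o)$. If all $\Re\ell_j(o)>0$, only $B=\emptyset$ contributes, and the formula holds.

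Now move $o$ along a generic path. The term of $B$ changes only when one of the $r$ independent affine functions $a_j$ ($j\in B$) and $\Re\ell_j(o_B)$ ($j\notin B$) changes sign. For $j\notin B$, the coefficient of $y_j$ in $o_{B\cup\{j\}}-o$ is a negative multiple of $\Re\ell_j(o_B)$, and where it vanishes the other coefficients agree with those of $B$. So when $\Re\ell_j(o_B)$ becomes negative, the term of $B$, if present, loses a residue, and exactly this residue appears as the term of $B\cup\{j\}$. The sum is constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{explicit}]
Fix $\lambda_0\in c+i\fa^*$, and take $q$ from Lemma \ref{killpoles}. For a Paley--Wiener function $\psi$, the number $\cJ_\chi^{(l)}(q\psi)$ is the coefficient of $z^l$ in the continuation, from $\Re z\ll0$, of
$$\sum_\pi\int_{L_\pi^\temp}q(\lambda)\psi(\lambda)A_\pi(\lambda,z)\,d\lambda.$$
By partial fractions over $\CC(z)$, each integrand is a linear combination of functions as in Lemma \ref{shift}, with denominators formed from the original forms. The integral of such a function over a contour with all $\Re\ell_j>0$ is entire in $z$. This provides the continuation.

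Apply Lemma \ref{shift} with $o=c_{L_\pi}+\delta\varepsilon_{L_\pi}$, where $\delta$ is small and $z\ne0$ is much smaller. By \eqref{pointed}, the terms on each flat add up to a Jeffrey--Kirwan residue. Each contour is a translate of some $L^\temp+\delta\varepsilon_L$ by a normal vector proportional to $z$, so we may take Laurent coefficients under the integral sign. We get
$$\cJ_\chi^{(l)}(q\psi)=\sum_\pi\sum_L\int_{L^\temp+\delta\varepsilon_L}\Res_L(q\psi A_\pi)\,d\lambda.$$

The right hand side is a finite sum, independent of small $\delta$. Letting $\delta\to0^+$ exhibits it as the value at $\psi$ of a spectral distribution. By Lemma \ref{unique}, that distribution equals $q\cJ_\chi^{(l)}$ on $c+i\fa^*$. Dividing by $q$ near $\lambda_0$, and using a partition of unity, we obtain \eqref{explicit-eq}.

Finally, the distribution determines the functions $j_{L,\gamma}$. For $L$ of the largest dimension, restrict it to the complement of the poles and of the other flats; then subtract these terms and continue. So the last assertion follows from Theorem \ref{main}(2).
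\end{proof}

\begin{example}
Let $G=\PGL_2$, identify $\fa_\CC^*$ with $\CC$ by $\lambda\mapsto\ip{\lambda,v}$, and let $E_i=\{s_i\}$ be generic. The forms \eqref{charged} are $\pm\lambda-s_i$. The points $\lambda=\pm s_i$ contribute precisely when $\Re s_i>0$. The poles of Eisenstein series contribute no residue, because of their orientation; the residual spectrum is already among the $L_\pi$. These are the discrete terms found in \cite[\S3.7]{Sa17}.
\end{example}

\section{Absolute convergence for general linear groups}

Let $G$ be as in Theorem \ref{mainGL}, and let $\fX$ be the set of all cuspidal data. We repeat the proof of Theorem \ref{variation} in a smaller class of packets.

\subsection{Bounds for Eisenstein series}

We use a theorem of Chaudouard \cite[Theorem 3.9.2.1]{Ch}, which extends work of Lapid \cite{La06,La13}. For a general linear group and a fixed level, there are $N$ and $N'$ such that, for every $b$, there are a constant $c>0$ and a continuous seminorm $\mathfrak n$ on $\cS(G(\A))$ with
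$$\sum_e|\cE(\pi_\lambda(f)e,\lambda)(g)|^2\le\mathfrak n(f)^2\,\|g\|_G^N\,(1+|\lambda|+\Lambda_\pi)^{-b}.$$
Here $\pi$ is any irreducible discrete representation of a Levi subgroup, $\Lambda_\pi$ measures the size of its Archimedean component, and $\pi_\lambda$ is the induced representation. The estimate holds for $H_G(g)=0$, and for $\lambda$ trivial on $\fa_G$ with $|\Re\lambda|<c(1+|\Im\lambda|+\Lambda_\pi)^{-N'}$. At a fixed level, $\sum_\pi(1+\Lambda_\pi)^{-b}$ converges for large $b$ \cite{Mu98}.

\begin{lemma}\label{schwartzdensity}
There is an $N_0$ with the following property. If all derivatives of $F_1,F_2$ on $[G]_Q$ are $O(\|g\|_Q^{-N_0})$, then for each $L$ the density of $\sum_{L_\pi=L}\Pl_\pi(F_1,F_2)$ is a Schwartz function, depending continuously on $(F_1,F_2)$.
\end{lemma}

\begin{proof}
Restricting to the $K$-translates of $M_Q(\A)$, and lifting along the center, we reduce to the case where $Q=G$ is a product of general linear groups. The estimate above is multiplicative in products. By the Dixmier--Malliavin theorem, each $F_i$ is a finite sum of convolutions of functions of the same kind with test functions $f$. Integrate the estimate against these functions, taking the Fourier transform along $\fa_G$. This gives rapid decay of $A_\pi$ in $\lambda$ and $\Lambda_\pi$ on the stated regions. Cauchy's inequalities give the same for all its derivatives on $L^\temp$. Now sum over $\pi$. Continuity follows from the closed graph theorem.
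\end{proof}

\subsection{Regular packets}

Call a packet on $\cL\in\fL$ at $c$ \emph{regular} if its distribution is a finite sum of terms
\begin{equation}\label{regular}
\psi\longmapsto\lim_{\delta\to0^+}\int_{\cL'\cap(c+iV^*)}D\psi(x)\,\frac{g(x)}{p(x+\delta u)}\,dx.
\end{equation}
Here $\cL'\subset\cL$ belongs to $\fL$, the operator $D$ has constant coefficients, and $g$ is a Schwartz function. The polynomial $p$ is a product of elements of $\cH$ that is non-zero on $\cL'$, and $u$ is a generic real vector in the direction of $\cL'$.

Call the packet \emph{Schwartz} if only $\cL'=\cL$ and $p=1$ occur. This means that its coefficients, in the proof of Lemma \ref{division}, are Schwartz functions times $e^{\ip{c,\cdot}}$. A suitable product of elements of $\cH$, non-zero on $\cL$, takes a regular packet to a Schwartz packet.

When $u$ crosses a wall, the distribution $1/p(x+0u)$ changes by a residue along that wall, so \eqref{regular} changes by terms of the same type on smaller flats. Tangential derivatives can be integrated by parts. We may therefore prescribe $u$ for each $\cL'$, and use only derivatives in fixed transversal directions. In this \emph{normal form} the distribution determines the functions $g/p$, as at the end of the proof of Theorem \ref{explicit}.

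\begin{proposition}\label{regulartame}
Lemma \ref{unique} and Propositions \ref{convex} and \ref{ray} hold with regular packets in both hypotheses and conclusions. For our groups, so does Proposition \ref{kerneltame}.
\end{proposition}

\begin{proof}
Suppose that a regular packet on $\cL$ is killed by a polynomial which is non-zero on $\cL$. Then the terms with $\cL'=\cL$ in its normal form vanish, so it is a sum of regular packets on smaller flats. This replaces Lemma \ref{split}, and gives Lemma \ref{unique}.

Next, let $c_j,c_{j+1}$ be consecutive centers on $\cL$ in Proposition \ref{convex}. The hyperplanes $\Re\ell=0$, for $\ell\in\cH$ non-constant on $\cL$, divide $\Re\cL$ into chambers. Choose one whose closure contains both centers. Consider packets whose coefficients are sums of convolutions of a function that is Schwartz at both centers with the inverse Laplace transform of some $1/p$, taken in that chamber. These packets are regular at both centers and between them. By the geometric series in the proof of Lemma \ref{division}, they can be divided by any $\ell\in\cH$ within the same class.

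In the proof of Proposition \ref{convex}, enlarge $p$ so that all $p(\partial)\Phi_{i,\cL}$ are Schwartz. The same estimate shows that $\Omega_j$ is Schwartz at both centers, so $\Theta_j$ can be taken in the class just described. We define $B_j$ using this class. The proof of Proposition \ref{ray} then applies unchanged: in its first step, $I_{j,s}$ multiplies the distribution by $1/\ell$, which is smooth with bounded derivatives.

For Proposition \ref{kerneltame}, Lemmas \ref{seminorms} and \ref{schwartzdensity} show that the measures on the right hand side of \eqref{solved} have Schwartz densities, once $r$ is large. For generic $\lambda$, the function $\omega_\gamma(\lambda,t)$ is an exponential polynomial in $t$. Its coefficients are rational in $\lambda$, with poles where two characteristic roots meet. Evaluating it at $\lambda+\delta u$, and letting $\delta\to0^+$ term by term, writes $\Phi$ as a sum of regular packets on the same graphs as before.
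\end{proof}

\begin{proof}[Proof of Theorem \ref{mainGL}]
The set $\fX$ is of finite type by Lemma \ref{finitetype}. By Proposition \ref{regulartame}, the proof of Theorem \ref{variation} expresses $\cJ_\fX^{(0)}$ as a finite sum of terms \eqref{regular} on $\fa_\CC^*$. Put it in normal form, with $u=\varepsilon_L$, with derivatives normal to $L$, and with one denominator $p_L$ for each $L$.

The numerators $g_{L,\gamma}$ are continuous bilinear functions of the presentations. By uniqueness of the normal form, they depend only on $(\varphi_1,\varphi_2)$ and are invariant. Put $g_{\chi,L,\gamma}=g_{L,\gamma}(\varphi_{1,\chi},\varphi_2)$. By Proposition \ref{multipliers}, the sum over $\chi$ converges unconditionally in the Schwartz space of $L^\temp$. This is a nuclear Fr\'echet space, so the sum converges absolutely.
\end{proof}

\begin{remark}
For $K$-finite functions, uniqueness also gives $g_{\chi,L,\gamma}=p_L\,j_{L,\gamma}$. The same proof applies to each Laurent coefficient in the critical case, with the presentations in place of the $\varphi_i$.
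\end{remark}

\end{document}
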